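\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\crk}{\operatorname{corank}}
\newcommand{\Mn}{\operatorname{M}_n}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Fbar}{\overline{F}}

\begin{document}

\title[Commutators and symbol length]
{Commutators and the symbol length of central simple algebras}
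\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over a field of cohomological dimension at most two
containing a primitive $e$th root of unity, a central simple algebra of
exponent $e$ and index $n$ is Brauer equivalent to a product of at most
$n^3$ symbol algebras of degree $e$. We deduce this from a criterion,
valid over any field, which involves only reduced norms and
multiplicative commutators.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $D$ be a central division algebra over $F$ of
degree $n \ge 2$ and exponent $e$. Assume that $F$ contains a primitive
$e$th root of unity. By the Merkurjev--Suslin theorem~\cite{ms}, $D$ is
Brauer equivalent to a tensor product of symbol algebras $(a,b)_e$. The
least number of factors in such a product is the {\em symbol length}
$\ell(D)$. The symbol length problem asks how large $\ell(D)$ can be in
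terms of $n$; see~\cite[Section~3]{abgv}. Clearly $\ell(D) \ge \log_e n$,
but the proof of the Merkurjev--Suslin theorem does not supply an upper
bound.

Our first main result gives a polynomial bound, for all degrees and
exponents, over fields of cohomological dimension two.

\begin{thm} \label{thm.cd2}
Suppose $\cd_p(F) \le 2$ for every prime $p$ dividing $e$. Then
$\ell(D) \le n^3$.
\end{thm}

The bound has to depend on $n$: Merkurjev~\cite{merkurjev} constructed
fields of cohomological dimension two carrying algebras of exponent $2$
and arbitrarily large index. For $e = 2$ the theory of quadratic forms
gives the exact value $\ell(D) = \log_2 n$ over such fields;
see~\cite{kahn}. For general $e$ the closest earlier result is due to
Matzri~\cite{matzri}. He bounds $\ell(D)$ in terms of $e$ and $m$ when $F$
is a $C_m$-field. For any field containing a $C_m$-field he deduces a
bound in terms of $n$ and $m$, which is exponential in $n$ or larger. We
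know of no earlier subexponential bound in the generality of
Theorem~\ref{thm.cd2}. Much more is known for special algebras. Rosset and
Tate~\cite{rt} treated algebras of prime degree, Tignol~\cite{tignol}
showed that $\ell(D) \le n/e$ if $D$ is a symbol algebra of degree $n$,
and Belmans and Van den Bergh~\cite{bvdb} recently proved that division
algebras of degree $5$ are cyclic. For $p$-algebras in characteristic $p$,
which we do not consider, Florence~\cite{florence} obtained a linear bound.

Theorem~\ref{thm.cd2} follows from our second main result, which makes no
assumption on the cohomological dimension.

\begin{thm} \label{thm.main}
Suppose there are $\xi \in F^\times$ and $c \in D^\times$ such that
\begin{enumerate}
\item[(i)] $\xi^{n/e} \Nrd(c)$ is a primitive $e$th root of unity, and
\item[(ii)] $\xi c^e$ lies in the commutator subgroup
$[D^\times, D^\times]$.
\end{enumerate}
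Then $\ell(D) \le n^3$.
\end{thm}

Condition (i) implies $\Nrd(\xi c^e) = 1$. Thus (ii) asks for the
vanishing of one element of the reduced Whitehead group
$\SK_1(D) = \ker(\Nrd)/[D^\times, D^\times]$. Taking $c = 1$, we obtain
the following.

\begin{cor} \label{cor.sk1}
Suppose $F$ contains a primitive $n$th root of unity $\zeta$. If $\zeta$
is a product of commutators in $D^\times$, and in particular if
$\SK_1(D) = 1$, then $\ell(D) \le n^3$. \qed
\end{cor}

Recall that $\zeta$ is a single commutator if and only if $D$ is a symbol
algebra of degree $n$. So Corollary~\ref{cor.sk1} extends Tignol's
theorem, with a weaker bound, from one commutator to any number of them.

We do not solve the symbol length problem over arbitrary fields. The
hypothesis of Theorem~\ref{thm.main} can fail (Example~\ref{ex.fail}), and
we do not know whether a polynomial bound holds without it.

Here is a plan of the paper. Section~\ref{sect.commutators} contains an
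auxiliary bound on the number of commutators needed in (ii). In
Section~\ref{sect.k2} we reduce Theorem~\ref{thm.main} to the construction
of a $K_2$-class with prescribed residues on the Severi--Brauer variety of
$D$. In Section~\ref{sect.curve} we turn a product of commutators into a
curve of controlled genus which splits $D$. This curve yields the required
class in Section~\ref{sect.main}. Theorem~\ref{thm.cd2} is deduced in
Section~\ref{sect.cd2}. The last section concerns fields of iterated
Laurent series.

\subsection*{Notation and terminology}
The symbols $F$, $D$, $n$ and $e$ keep the above meaning throughout. Since
$D$ is not commutative, $F$ is infinite. Since $n$ and $e$ have the same
prime factors, $n$ is invertible in $F$, so every subfield of $D$
containing $F$ is separable over $F$. We fix an algebraic closure $\Fbar$
and an isomorphism $D \otimes_F \Fbar \simeq \Mn(\Fbar)$. Eigenvalues of
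elements of $D$ refer to this isomorphism. We write
$[a,b] = aba^{-1}b^{-1}$. The Milnor $K$-groups of a field $E$ are denoted
by $K_i E$ and are written additively. Degrees of divisors on curves, and
Euler characteristics, are taken over $F$.

\section{Products of commutators}
\label{sect.commutators}

In this section we use the Euclidean algorithm in the ring $R = D[t]$,
where $t$ is a central variable; cf.~\cite{ore}. If $u \in R$ is monic of
degree $k$, then $\Nrd(u) \in F[t]$ is monic of degree $kn$. Its value at
$\theta \in \Fbar$ is the determinant of $u(\theta) \in \Mn(\Fbar)$.

\begin{defn}
A {\em balanced pair} of degree $k$ is a pair $(u,v)$ of monic polynomials
of degree $k$ in $R$, with nonzero constant terms, such that
$\Nrd(u) = \Nrd(v)$. Its {\em value} is $v(0)u(0)^{-1} \in D^\times$.
\end{defn}

\begin{lem} \label{lem.euclid}
Let $(u,v)$ be a balanced pair of degree $k \ge 1$ with value $g$, and set
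$W = \{ y \in R \mid \deg y < k, \ vy \in Ru \}$. Then
\begin{enumerate}
\item[(a)] $\dim_F W \ge
\sum_{\theta \in \Fbar} \crk u(\theta) \cdot \crk v(\theta) \ge 1$.
\item[(b)] If $0 \ne y \in W$, then $g$ is a product of at most
$1 + \deg y$ commutators. In particular, $g$ is a product of at most $k$
commutators.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Division with remainder identifies $W$ with the kernel of left
multiplication by $v$ on the finite-dimensional $F$-vector space $R/Ru$.
So $W$ has the same dimension as the cokernel $R/(vR + Ru)$. After
extending scalars to $\Fbar$, evaluation at the distinct roots $\theta$ of
$\Nrd(u)$ maps this cokernel onto
\[ \bigoplus_\theta \Mn(\Fbar) \big/
   \bigl( v(\theta) \Mn(\Fbar) + \Mn(\Fbar) u(\theta) \bigr). \]
The summand indexed by $\theta$ has dimension
$\crk u(\theta) \cdot \crk v(\theta)$. This is positive because
$\Nrd(u) = \Nrd(v)$.

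(b) We argue by induction on $k$, noting that the balanced pair of degree
$0$ has value $1$. Write $vy = y'u$. Then $y$ and $y'$ have the same
degree, the same leading coefficient $l$, the same reduced norm and the
same order of vanishing at $t = 0$. Dividing both by a power of $t$, we
may assume that $y(0)$ and $y'(0)$ are nonzero. From
$v(0)y(0) = y'(0)u(0)$ we get
\[ g = y'(0)y(0)^{-1} \cdot [y(0), u(0)] . \]
The first factor is the value of the balanced pair $(yl^{-1}, y'l^{-1})$,
which has degree $\deg y < k$. By induction it is a product of at most
$\deg y$ commutators. The last assertion follows, since $W \ne 0$ by (a).
\end{proof}

\begin{prop} \label{prop.width}
Every $g \in [D^\times, D^\times]$ is a product of $n$ commutators.
\end{prop}

\begin{proof}
Suppose $g = [a_1,b_1] \cdots [a_k,b_k]$ with $k > n$. We show that $k-1$
commutators suffice. Multiplying the $a_i$ by elements of $F^\times$, we
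may assume that no two of them have a common eigenvalue.

There are conjugates $a_i'$ of $a_i$ such that
$g = a_1 \cdots a_k (a_1' \cdots a_k')^{-1}$. Indeed, if $g_1$ is the
product of the last $k-1$ commutators, then $g = a_1 g_1 (a_1')^{-1}$ with
$a_1' = g_1^{-1} b_1 a_1 b_1^{-1} g_1$, and we use induction. Thus $g$ is
the value of the balanced pair
\[ u = (t - a_1') \cdots (t - a_k'), \qquad
   v = (t - a_1) \cdots (t - a_k). \]
Each $a_i$ is diagonalizable over $\Fbar$. So if $\theta$ is an eigenvalue
of $a_i$ of multiplicity $m$, then $u(\theta)$ and $v(\theta)$ have corank
at least $m$. By Lemma~\ref{lem.euclid}(a), $\dim_F W \ge kn > \dim_F D$.
Hence the coefficient of $t^{k-1}$ vanishes for some nonzero $y \in W$.
Now apply Lemma~\ref{lem.euclid}(b).
\end{proof}

\section{Residues on a Severi--Brauer variety}
\label{sect.k2}

We first recall the formalism of residues; see~\cite[Sections 1--4]{rost}.
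For a discrete valuation with uniformizer $\varpi$, the residue map on
Milnor $K$-theory is normalized by
$\partial\{\varpi, u_2, \dots, u_i\} = \{\bar u_2, \dots, \bar u_i\}$ for
units $u_j$. For a unit $u$ and any class $\gamma$ one has
\begin{equation} \label{e.sign}
\partial(\{u\} \cdot \gamma) = -\{\bar u\} \cdot \partial \gamma, \qquad
\partial(\gamma \cdot \{u\}) = \partial\gamma \cdot \{\bar u\}.
\end{equation}
For an $F$-scheme $X$ of finite type the residue maps make
$\bigoplus_{x \in X} K_* F(x)$ into a complex. A proper morphism induces a
push-forward map on these complexes. It is given by the norm at points
where the extension of residue fields is finite, and by zero at other
points. Push-forward is functorial and commutes with $\partial$;
see~\cite[Proposition~4.6]{rost}.

From now on $Y$ is the Severi--Brauer variety of $D$. For a field
extension $E/F$, the {\em degree} of a divisor on $Y_E$ is its degree in
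$\PP^{n-1}$ over an algebraic closure of $E$. A divisor of degree $0$ is
principal, and the degrees of the divisors on $Y$ are exactly the
multiples of $e$; see~\cite[Section~5.4]{gs}. We fix a divisor $Z$ of
degree $e$ on $Y$.

For $a \in E^\times$ and a divisor $\Delta = \sum m_V V$ on $Y_E$, set
\[ a \otimes \Delta = (a^{m_V})_V \in \bigoplus_V K_1 E(V). \]
Thus $\partial\{f, a\} = a \otimes \dv(f)$ for $f \in E(Y)^\times$. If
$E'/E$ is finite, we write $\N_{E'/E}$ for push-forward along
$Y_{E'} \to Y_E$. It multiplies degrees of divisors by $[E':E]$. For
$a \in E^\times$, $a' \in (E')^\times$ and divisors $\Delta$ on $Y_E$ and
$\Delta'$ on $Y_{E'}$, we have the projection formulas
\[ \N_{E'/E}(a \otimes \Delta') = a \otimes \N_{E'/E}\Delta', \qquad
   \N_{E'/E}(a' \otimes \Delta_{E'}) = \N_{E'/E}(a') \otimes \Delta . \]

We shall use the following three theorems.
\begin{enumerate}
\item[(K1)] (Rosset--Tate~\cite{rt}) If $E/F$ is a finite extension and
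$a, b \in E^\times$, then $\N_{E/F}\{a,b\}$ is a sum of at most $[E:F]$
symbols in $K_2 F$.
\item[(K2)] (Merkurjev--Suslin~\cite{ms}) For every field $E \supset F$,
the map $\{a,b\} \mapsto (a,b)_e$ is an isomorphism from $K_2E/eK_2E$ onto
the $e$-torsion subgroup of $\Br(E)$.
\item[(K3)] (Suslin~\cite[Corollary~5.6]{suslin-torsion}) The map
$K_2 F \to K_2 F(Y)$ is injective, and its image is the kernel of
$\partial \colon K_2F(Y) \to \bigoplus_V K_1F(V)$, where $V$ runs over the
prime divisors of $Y$.
\end{enumerate}
By (K3) we may regard $K_2F$ as a subgroup of $K_2F(Y)$.

\begin{prop} \label{prop.k2}
Let $\omega \in F$ be a primitive $e$th root of unity, and suppose
$w \in K_2F(Y)$ satisfies $\partial w = \omega \otimes Z$. If $ew$ is a
sum of $r$ symbols in $K_2F$, then $\ell(D) \le r$.
\end{prop}

\begin{proof}
By (K2) the class of $D$ is the image of some $z \in K_2F$. Since $F(Y)$
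splits $D$, (K2) also gives $z = ew'$ for some $w' \in K_2F(Y)$. All
residues of $w'$ are killed by $e$, so $\partial w' = \omega \otimes \Delta$
for some divisor $\Delta$ on $Y$. Write $\Delta = jZ + \dv(f)$ with
$j \in \mathbb{Z}$. Then $w' - jw - \{f, \omega\}$ has no residues, so it
lies in $K_2F$ by (K3). Multiplying by $e$, we obtain
\[ z \equiv j \cdot (ew) \pmod{eK_2F}. \]
An integer multiple of a symbol is a symbol, and the proposition follows.
\end{proof}

\section{A spectral curve}
\label{sect.curve}

We now join a product of commutators to $1$ by a rational path of elements
of reduced norm one. Such paths are familiar from Voskresenski\u{\i}'s
description of $\SK_1$ by $R$-equivalence~\cite[Section~18.2]{vosk}. What
we need is the curve traced out by the eigenvalues along the path.

For a closed point $s$ of $\PP^1 \setminus \{0, \infty\}$, let
$\theta_s \in F(s)^\times$ be the value of the coordinate $t$ at $s$.

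\begin{prop} \label{prop.curve}
Suppose $g \in [D^\times, D^\times]$ generates a maximal subfield
$L = F(g)$ of $D$. Then there are an integral regular projective curve $C$
over $F$, a morphism $t \colon C \to \PP^1$ of degree $n$, a function
$\lambda \in F(C)^\times$ and a finite set $\Sigma$ of closed points of
$\PP^1 \setminus \{0,\infty\}$ with the following properties.
\begin{enumerate}
\item[(a)] $F(C)$ splits $D$.
\item[(b)] There is a unique point $x_0$ over $0$. The function $t$ is a
uniformizer at $x_0$, and there is an $F$-isomorphism $F(x_0) \simeq L$
taking $\lambda(x_0)$ to $g$.
\item[(c)] $\lambda$ takes the value $1$ at every point over $\infty$.
\item[(d)] All zeros and poles of $\lambda$ lie over $\Sigma$, and
$\sum_{s \in \Sigma} [F(s):F] \le n^2$. For every $s \in \Sigma$,
\[ \sum_{x \mid s} v_x(\lambda) \, [F(x):F(s)] = 0 . \]
\item[(e)] Let $\ff$ be the polar divisor of $t$. Every divisor on $C$ is
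linearly equivalent to $\fd + j\ff$, where $j \in \mathbb{Z}$ and $\fd$ is
effective of degree at most $n^3 - n^2 - 1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop.width}, $g = [a_1,b_1] \cdots [a_n,b_n]$. In the
division algebra $D \otimes_F F(t)$ set
\[ \lambda = [t - a_1, b_1] \cdots [t - a_n, b_n] . \]
Then $\Nrd(\lambda) = 1$, and $\lambda$ is regular at $t = 0$ and at
$t = \infty$, with values $g$ and $1$. So its reduced characteristic
polynomial $\Phi(t,T) \in F(t)[T]$ specializes to the minimal polynomial
of $g$ at $t = 0$, and to $(T-1)^n$ at $t = \infty$. In particular $\Phi$
is irreducible, and $F(t,\lambda)$ is a maximal subfield of
$D \otimes_F F(t)$. Let $C$ be the regular projective curve with this
function field. Parts (a), (b) and (c) follow.

(d) Let $P = \prod_i \Nrd(t - a_i)$. It has degree $n^2$, and
$P(0) \ne 0$. Let $\Sigma$ be its set of zeros. By Jacobi's formula for
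the minors of an inverse matrix, every exterior power of $(t-a_i)^{-1}$
has polynomial entries after multiplication by $\Nrd(t-a_i)$. The
coefficients of $\Phi$ are, up to sign, the traces of the exterior powers
of $\lambda$. Hence $P\Phi \in F[t,T]$. As $\Phi$ is monic with constant
term $\pm 1$, the function $\lambda$ is a unit at all points not lying
over $\Sigma$. The displayed sum is the valuation at $s$ of
$\N_{F(C)/F(t)}(\lambda) = 1$.

(e) Since $\Phi$ is regular at $t = \infty$, the polynomial $P\Phi$ has
degree at most $n^2$ in $t$. So $(t,\lambda)$ maps $C$ birationally onto a
curve $C' \subset \PP^1 \times \PP^1$ of bidegree $(d,n)$ with
$d \le n^2$, and $\chi(\cO_{C'}) = 1 - (d-1)(n-1)$. The curve $C'$ has the
rational point $(\infty, 1)$. On the other hand, $C$ maps to $Y$ by (a),
so it has no rational point. Thus the normalization map $C \to C'$ is not
an isomorphism, and
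\[ \chi(\cO_C) \ge \chi(\cO_{C'}) + 1 \ge 1 - \delta,
   \qquad \text{where } \delta = (n^2-1)(n-1) - 1 . \]
By the Riemann--Roch theorem, a divisor of degree at least $\delta$ is
linearly equivalent to an effective divisor. Since $\deg \ff = n$, adding
a multiple of $\ff$ brings the degree of any divisor into the range from
$\delta$ to $\delta + n - 1 = n^3 - n^2 - 1$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}
\label{sect.main}

Set $\omega = \xi^{n/e}\Nrd(c)$ and $g = \xi c^e$. We will construct an
element $w$ as in Proposition~\ref{prop.k2} by transferring the symbol
$\{t,\lambda\}$ from the spectral curve to $Y$. This is an explicit form
of the link between $K_1(D)$ and $H^1(Y, \mathcal{K}_2)$ used
in~\cite{ms}.

\smallskip
{\bf Step 1.} We may assume that $F(g) = F(c)$ is a maximal subfield $L$
of $D$. Indeed, replacing $c$ by $c\,[a,b]$ changes neither $\omega$ nor
the class of $g$ modulo $[D^\times, D^\times]$. Over $\Fbar$ every matrix
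of determinant $1$ is a commutator. So the condition that $(c\,[a,b])^e$
have $n$ distinct eigenvalues defines a nonempty open set of pairs
$(a,b)$. Since $F$ is infinite, this set meets $D^\times \times D^\times$.

Let $C$, $t$, $\lambda$ and $\Sigma$ be as in
Proposition~\ref{prop.curve}, and identify $F(x_0)$ with $L$. Put
$\gamma = \{t, \lambda\} \in K_2F(C)$. Its residues are
\begin{equation} \label{e.gamma}
\partial_x \gamma =
\begin{cases}
 g & \text{if $x = x_0$,} \\
 \theta_s^{-v_x(\lambda)} & \text{if $x$ lies over $s \in \Sigma$,} \\
 1 & \text{otherwise.}
\end{cases}
\end{equation}

\smallskip
{\bf Step 2.} We set up a correspondence between $C$ and $Y$. The scheme
$C \times Y$ is integral and regular. Let $q \colon C \times Y \to Y$ be
the projection. The generic fiber of $C \times Y \to C$ is a projective
space over $F(C)$. Choose a hyperplane in it, and let
$I \subset C \times Y$ be its closure. Then $I$ is flat over $C$. Its
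fiber $I_x$ over a closed point $x$ is therefore an effective divisor of
degree $1$ on $Y_{F(x)}$. In particular, $I_x$ is integral.

The divisor $eI - C \times Z$ has degree $0$ on the generic fiber. Hence
there are $h \in F(C \times Y)^\times$ and a divisor $\fm = \sum m_x x$ on
$C$ such that
\[ \dv(h) = eI - C \times Z - \fm \times Y . \]
Multiplying $h$ by an element of $F(C)^\times$, we may assume that
$\fm = \fd + j\ff$, as in Proposition~\ref{prop.curve}(e). For each closed
point $x \in C$ choose a uniformizer $\varpi_x \in F(C)$, and let
$h_x \in F(x)(Y)^\times$ be the restriction of $\varpi_x^{m_x} h$ to
$x \times Y$. Then
\begin{equation} \label{e.hx}
\dv(h_x) = eI_x - Z_{F(x)} .
\end{equation}

By Proposition~\ref{prop.curve}(d), the divisors on the right-hand sides
below have degree $0$. So there are $f_s \in F(s)(Y)^\times$, for
$s \in \Sigma$, and $f_0 \in F(Y)^\times$ with
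\[ \dv(f_s) = \sum_{x \mid s} v_x(\lambda) \N_{F(x)/F(s)} I_x , \qquad
   \dv(f_0) = \N_{L/F} I_{x_0} - \tfrac{n}{e} Z . \]
Comparing divisors by means of~\eqref{e.hx}, we find constants
$\kappa_s \in F(s)^\times$ and $\kappa_0 \in F^\times$ such that
\begin{equation} \label{e.kappa}
\prod_{x \mid s} \N_{F(x)/F(s)}(h_x)^{v_x(\lambda)} = \kappa_s f_s^e ,
\qquad \N_{L/F}(h_{x_0}) = \kappa_0 f_0^e .
\end{equation}

\smallskip
{\bf Step 3.} Let $\gamma_I$ be the image of $\gamma$ in $K_2F(I)$, and
let $w_C = q_*(\gamma_I) \in K_2F(Y)$. (If $I$ does not dominate $Y$, then
$w_C = 0$.) Define
\begin{equation} \label{e.w}
w = w_C + \sum_{s \in \Sigma} \N_{F(s)/F}\{f_s, \theta_s\}
    - \N_{L/F}\{h_{x_0}, c\} - \{f_0, \xi\} .
\end{equation}
We claim that $\partial w = \omega \otimes Z$.

The functions $t$ and $\lambda$ are units along every prime divisor of $I$
which dominates $C$. The other prime divisors of $I$ are the $I_x$, and
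$\varpi_x$ is a uniformizer along $I_x$. Thus
$\partial \gamma_I = \sum_x \partial_x\gamma \otimes I_x$. Applying $q_*$
and using~\eqref{e.gamma}, we obtain
\[ \partial w_C = \N_{L/F}(g \otimes I_{x_0})
   - \sum_{s \in \Sigma} \N_{F(s)/F}\bigl(\theta_s \otimes \dv(f_s)\bigr). \]
The sum over $\Sigma$ is cancelled by the residues of the second term
of~\eqref{e.w}. Since $g = \xi c^e$ and $\N_{L/F}(c) = \Nrd(c)$, we also
have
\begin{align*}
\N_{L/F}(g \otimes I_{x_0})
  &= \xi \otimes \N_{L/F} I_{x_0} + \N_{L/F}(c \otimes eI_{x_0}), \\
\partial \N_{L/F}\{h_{x_0}, c\}
  &= \N_{L/F}(c \otimes eI_{x_0}) - \Nrd(c) \otimes Z, \\
\partial \{f_0, \xi\}
  &= \xi \otimes \N_{L/F} I_{x_0} - \xi^{n/e} \otimes Z .
\end{align*}
Subtracting the last two lines from the first gives
$\partial w = \xi^{n/e}\Nrd(c) \otimes Z$, which proves the claim.

\smallskip
{\bf Step 4.} We now compute $ew$. Let
$\sigma = \{h, t, \lambda\} \in K_3 F(C \times Y)$. The fibers of $q$ have
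dimension one, so $q_*\sigma = 0$ and therefore $q_* \partial\sigma = 0$.
This is Weil reciprocity for the curve $C_{F(Y)}$. Only prime divisors
dominating $Y$ contribute, so the components of $C \times Z$ do not. The
divisor $I$ contributes $ew_C$. The only other contributions come from the
divisors $x \times Y$. By~\eqref{e.sign}, the residue of $\sigma$ along
$x \times Y$ is
\[ - m_x z_x - \{h_x, \partial_x\gamma\}, \qquad \text{where }
   z_x = \partial_x\{\varpi_x, t, \lambda\} \in K_2F(x) . \]
Using~\eqref{e.gamma} and~\eqref{e.kappa}, we conclude that
\[ ew_C = \sum_x m_x \N_{F(x)/F}\, z_x + \N_{L/F}\{h_{x_0}, \xi c^e\}
   - \sum_{s \in \Sigma} \N_{F(s)/F}\{\kappa_s f_s^e, \theta_s\} . \]
The middle term equals $\{\kappa_0 f_0^e, \xi\} + e\N_{L/F}\{h_{x_0}, c\}$.
When we substitute this into $e$ times~\eqref{e.w}, the terms involving
$f_s$, $f_0$ and $h_{x_0}$ cancel. What remains is
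\begin{equation} \label{e.final}
ew = \sum_x m_x \N_{F(x)/F}\, z_x + \{\kappa_0, \xi\}
     - \sum_{s \in \Sigma} \N_{F(s)/F}\{\kappa_s, \theta_s\} .
\end{equation}

\smallskip
{\bf Step 5.} It remains to count the symbols in~\eqref{e.final}. At every
point $x$, at least one of $t$ and $\lambda$ is a unit. So $z_x$ is a
single symbol, by~\eqref{e.sign}. If $x$ lies over $\infty$, then
$\lambda(x) = 1$ and $z_x = 0$. Hence only points in the support of $\fd$
contribute to the first sum. By (K1), that sum is a sum of at most
$\deg \fd \le n^3 - n^2 - 1$ symbols. By (K1) again, the last sum
in~\eqref{e.final} is a sum of at most $n^2$ symbols. Altogether $ew$ is a
sum of at most $n^3$ symbols in $K_2F$, and Proposition~\ref{prop.k2}
gives $\ell(D) \le n^3$. \qed

\section{Proof of Theorem~\ref{thm.cd2}}
\label{sect.cd2}

We need two results about a perfect field $E$ of cohomological dimension
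at most two. By a theorem of Suslin~\cite[Theorem~24.8]{suslin-norm}, the
reduced norm is surjective for every central simple algebra over every
finite extension of $E$. By a theorem of Yanchevski\u{\i}~\cite{yan}, this
surjectivity property implies that $\SK_1(A) = 1$ for every central simple
$E$-algebra $A$. So $\Nrd \colon K_1(A) \to E^\times$ is bijective.

We claim that, under the hypothesis of Theorem~\ref{thm.cd2}, the map
\[ \Nrd \colon K_1(D) = D^\times/[D^\times, D^\times] \longrightarrow
   F^\times \]
is bijective as well. By restriction and transfer, an element of its
kernel or cokernel which becomes trivial over an extension of degree $m$
is killed by $m$. In particular, the kernel and cokernel are killed by
$n$. Let $p$ be a prime dividing $n$, and let $E$ be a maximal
prime-to-$p$ extension of $F$. Then $E$ is perfect, because $p$ is not the
characteristic of $F$. Its absolute Galois group is a Sylow pro-$p$
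subgroup of that of $F$, so $\cd(E) = \cd_p(F) \le 2$. By the previous
paragraph, every element of the kernel or cokernel becomes trivial over
$E$. It is then trivial over a finite subextension of $E/F$, so its order
is prime to $p$. This holds for every $p$ dividing $n$, and the claim
follows.

Now choose $c \in D^\times$ whose reduced norm is a primitive $e$th root
of unity. Then $\Nrd(c^e) = 1$, so $c^e \in [D^\times, D^\times]$. Thus
Theorem~\ref{thm.main} applies with $\xi = 1$. \qed

\section{An example}
\label{sect.example}

Theorem~\ref{thm.cd2} also gives a polynomial bound over certain fields of
arbitrarily large cohomological dimension.

\begin{cor} \label{cor.laurent}
Let $F = k((t_1)) \cdots ((t_r))$, where $\cd_p(k) \le 2$ for every prime
$p$ dividing $e$. Then $\ell(D) \le n^3 + r$.
\end{cor}

\begin{proof}
The $e$th roots of unity lie in $k$. Let $E$ be a field containing $k$. By
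Witt's theorem \cite[Section~6.3]{gs}, a class $\alpha \in \Br(E((t)))$
killed by $e$ has the form $\alpha_0 + (a,t)_e$, with $a \in E^\times$ and
$\alpha_0 \in \Br(E)$ killed by $e$. The classes $\alpha$ and $\alpha_0$
agree over $E((t^{1/e}))$, and this extension of $E$ preserves the index
of $\alpha_0$. So the index of $\alpha_0$ divides that of $\alpha$.

Applying this $r$ times, we write the class of $D$ as a sum of $r$ symbols
and a class in $\Br(k)$ of index dividing $n$ and exponent $e_0$ dividing
$e$. If $e_0 > 1$, apply Theorem~\ref{thm.cd2} to the latter class, and
note that a symbol algebra of degree $e_0$ is Brauer equivalent to one of
degree $e$.
\end{proof}

Over these fields the hypothesis of Theorem~\ref{thm.main} need not hold.
The reason lies in the well-known computation of $\SK_1$ for totally
ramified division algebras; cf.~\cite[Chapter~11]{tw}.

\begin{example} \label{ex.fail}
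Let $p$ be an odd prime, $F = \mathbb{C}((t_1)) \cdots ((t_4))$ and
\[ D = (t_1,t_2)_p \otimes_F (t_3,t_4)_p . \]
This is a division algebra of twisted Laurent series, with $n = p^2$ and
$e = p$. Taking leading terms gives a homomorphism $a \mapsto \tilde a$
from $D^\times$ onto the group of nonzero monomials. The commutator
subgroup of the latter group is $\mu_p$.

The $p$th power of a monomial is central, so the reduced norm of a
monomial is its $p^2$th power. If $\tilde a = 1$, then $\Nrd(a)$ has
leading term $1$, since by Wedderburn's factorization theorem it is a
product of conjugates of $a$. Hence $\Nrd(c)$ has leading term
$\tilde c^{\,p^2}$ for every $c \in D^\times$.

Now suppose $\xi c^p \in [D^\times, D^\times]$. Then
$\tilde\xi \tilde c^{\,p} \in \mu_p$, and the leading term of
$\xi^p \Nrd(c)$ is $(\tilde\xi \tilde c^{\,p})^p = 1$. So conditions (i)
and (ii) of Theorem~\ref{thm.main} cannot both hold, although
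$\ell(D) = 2$.
\end{example}

\end{document}
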